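\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{assumption}[Thm]{Assumption}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\pvd}{\mathrm{pvd}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\lten}{\otimes^{\mathbf L}}
\newcommand{\cc}{{\mathcal C}}
\newcommand{\cdg}{{\mathcal C}_{\mathrm{dg}}}
\newcommand{\cd}{{\mathcal D}}
\newcommand{\ch}{{\mathcal H}}
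\newcommand{\ct}{{\mathcal T}}
\newcommand{\bS}{\mathbb S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}

\begin{document}
\title{Recognition and reachability for graded cluster categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cc$ be a Hom-finite algebraic triangulated category over a field, with Serre functor $\bS$ and a locally bounded $2$-cluster-tilting subcategory $\ct$ with split residue fields. We prove that $\cc$ is the cluster category of a quiver with a twisted potential. No Calabi--Yau structure on an enhancement is assumed, and the characteristic is arbitrary. If $\bS[-2]$ acts freely on the indecomposables of $\ct$, with finitely many orbits, then the twist can be removed and $\cc$ is the graded cluster category of an ordinary Jacobi-finite quiver with potential. This is a graded form of Amiot's conjecture.

We also show that the analogue of the reachability conjecture fails in every Calabi--Yau dimension $n\geq4$, and that the space of stability conditions of a non-degenerate Jacobi-finite quiver with potential can have infinitely many connected components.
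\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}
Amiot \cite{Amiot} and Guo \cite{Guo} attach to a suitable Calabi--Yau dg algebra $\Gamma$ a triangulated category $\per(\Gamma)/\pvd(\Gamma)$ with a cluster-tilting object. Two questions about this construction have been asked since its introduction.

The first is whether it produces all examples. Amiot's conjecture \cite{AmiotSurvey} predicts that a Hom-finite algebraic $2$-Calabi--Yau category with a cluster-tilting object comes from a quiver with potential. Keller--Reiten \cite{KR} had proved this when the quiver is acyclic. Kalck--Yang \cite{KY3} studied the conjecture through the connective cover of the derived endomorphism algebra. Keller--Liu \cite{KL}, building on Van den Bergh's work \cite{VdB}, proved it in characteristic zero under the additional hypothesis that a dg enhancement carries a right Calabi--Yau structure. In positive characteristic, Ladkani \cite{LadCY} found $2$-Calabi--Yau tilted algebras that are not Jacobian. For categories with a cluster-tilting \emph{subcategory}, Amiot--Oppermann \cite{AO} proved a recognition theorem. It applies when the subcategory, together with the action of $\bS[-2]$, is already known to come from an algebra of global dimension at most two.

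The second question is whether mutation produces all cluster-tilting objects. The reachability conjecture \cite[Conjecture~2.9]{BFL} predicts, in dimension two, that it does as soon as one cluster-tilting object $T$ is connected to $T[1]$. This is known for acyclic quivers \cite{BMRRT} and for Jacobian algebras with dense $g$-fans \cite{dense}. For acyclic quivers, the exchange graph is also connected in all higher dimensions \cite{ZZ}.

Fan--Wu \cite{FW} recently developed the theory of Adams-graded cluster and Higgs categories. In their setting, the Serre functor may be twisted by an automorphism, and a single triangulated category carries cluster-tilting subcategories of infinitely many dimensions. In this paper, we consider both questions in that setting. Once the twist is allowed, the first question has a positive answer for $2$-cluster-tilting subcategories. Once the dimension is raised, the second has a negative answer.

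\subsection{Main results}
Let $k$ be a field. Our recognition theorems use the following hypotheses.

\begin{assumption}\label{Ass}
\begin{enumerate}
\item $\cc$ is a Hom-finite, idempotent complete triangulated $k$-category with a $k$-linear dg enhancement $\cdg$ and a Serre functor $\bS$.
\item $\ct\subseteq\cc$ is a $2$-cluster-tilting subcategory. Its indecomposable objects $T_i$, $i\in I$, taken up to isomorphism, satisfy $\End(T_i)/\operatorname{rad}=k$.
\item $\ct$ is locally bounded: for each $i$, the spaces $\bigoplus_j\Hom(T_i,T_j)$ and $\bigoplus_j\Hom(T_j,T_i)$ are finite-dimensional.
\end{enumerate}
\end{assumption}

Condition (3) is automatic when $I$ is finite. The functor $\bS_2=\bS[-2]$ preserves $\ct$ and hence permutes $I$.

A \emph{twisted potential} on a quiver $Q$ consists of an automorphism $\sigma$ of the completed path algebra and one relation $f_\alpha$ for each arrow $\alpha$, such that
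\[\sum_\alpha \alpha f_\alpha=\sum_\alpha f_\alpha\,\sigma(\alpha).\]
It has a Ginzburg dg algebra $\Gamma(Q,\sigma,f)$; see Definition~\ref{Def:twisted}. An ordinary potential $W$ gives $\sigma=\mathrm{id}$ and $f_\alpha=\partial_\alpha W$. For linear $\sigma$ and homogeneous relations, the notion goes back to Artin--Schelter \cite{AS} and Bocklandt--Schedler--Wemyss \cite{BSW}. We need neither restriction.

\begin{Thm}[{\normalfont Theorem~\ref{Thm:twisted} and Proposition~\ref{Prop:CY}}]\label{Thm:A}
Under Assumption~\ref{Ass}, there are a quiver $Q$ with vertex set $I$, a twisted potential $(\sigma,f)$ on $Q$, and a triangle equivalence
\[\per(\Gamma(Q,\sigma,f))/\pvd(\Gamma(Q,\sigma,f))\xrightarrow{\ \sim\ }\cc\]
taking the representable modules to the objects $T_i$. It is induced by a quasi-equivalence of dg enhancements, and $T_{\sigma i}\cong\bS_2T_i$. If $I$ is finite and $\cc$ is $2$-Calabi--Yau, then $\sigma$ can be chosen to be the identity modulo the closed ideal generated by the $f_\alpha$.
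\end{Thm}

When $\bS_2$ acts freely, the twist can be turned into a grading.

\begin{Thm}[{\normalfont Theorem~\ref{Thm:graded}}]\label{Thm:B}
Under Assumption~\ref{Ass}, suppose that $\Z$ acts freely on $I$ through $\bS_2$, with finitely many orbits. Then there are a finite Adams-graded quiver $\overline Q$ and a Jacobi-finite potential $W$ of Adams degree $-1$ such that the graded Ginzburg dg algebra $B=\Gamma(\overline Q,W)$ satisfies
\[\cc\simeq\cc^{\Z}(B)=\per^{\Z}(B)/\pvd^{\Z}(B),\qquad \ct\simeq\add\{B(p)\mid p\in\Z\}.\]
\end{Thm}

Thus the graded form of Amiot's conjecture holds over every field and for every dg enhancement. In particular, Ladkani's phenomenon does not occur in the graded case.

We next turn to reachability. Let
\begin{equation}\label{eq:Lambda}
\Lambda=k\bigl(1\underset{y}{\overset{x}{\rightrightarrows}}2\underset{y}{\overset{x}{\rightrightarrows}}3\underset{y}{\overset{x}{\rightrightarrows}}4\bigr)/(x^2,y^2).
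\end{equation}
This is one of the algebras for which Dugas \cite{Dugas} showed that silting mutation is not transitive. Write $\cc_n(\Lambda)$ for its generalized $n$-cluster category.

\begin{Thm}[{\normalfont Theorem~\ref{Thm:reach}}]\label{Thm:C}
For every $n\geq4$, the Hom-finite $n$-Calabi--Yau category $\cc_n(\Lambda)$ contains $n$-cluster-tilting objects $T^{(m)}$, $m\in\Z$, with the following properties. Each $T^{(m)}$ is joined to $T^{(m)}[1]$ by four mutations, and the $T^{(m)}$ lie in pairwise different components of the mutation graph.
\end{Thm}

The obstruction is an involution that fixes every reachable object. This idea is due to Dugas, and a related one is used by Chang--Haiden--Schroll \cite{CHS} for exceptional sequences. It also applies to three-dimensional Ginzburg algebras, if one considers stability conditions \cite{Bri} in place of cluster-tilting objects.

\begin{Thm}[{\normalfont Theorem~\ref{Thm:stab}}]\label{Thm:D}
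Let $\Gamma$ be the complete Ginzburg dg algebra over $\mathbb C$ of the Markov quiver with Labardini-Fragoso's potential. Then $\Stab(\pvd(\Gamma))$ has infinitely many connected components.
\end{Thm}

These results do not settle either conjecture in its original form. We do not show that $\sigma$ can be taken to be the identity when $\cc$ is $2$-Calabi--Yau. We prove nothing about reachability for $n=2$ or $n=3$, and for $n=2$ our method cannot give a counterexample (Remark~\ref{Rem:two}).

\subsection{Contents}
Section~\ref{sec:prelim} introduces twisted potentials and recalls minimal models. In Section~\ref{sec:twisted}, we study the connective cover of $\ct$, bring its minimal model into a normal form, and prove Theorem~\ref{Thm:A}. Section~\ref{sec:graded} treats the graded case. Section~\ref{sec:reach} is independent of the preceding ones and contains the proofs of Theorems~\ref{Thm:C} and~\ref{Thm:D}.

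\subsection*{Notation and conventions}
We write $D$ for the $k$-dual. A dg category $\Gamma$ with object set $I$ is identified with the dg algebra $\bigoplus_{i,j}e_j\Gamma e_i$, where $e_j\Gamma e_i=\Gamma(i,j)$. Modules are right modules, and $P_i=e_i\Gamma$. The category $\per(\Gamma)$ is the thick closure of the $P_i$ in $\cd(\Gamma)$, and $\pvd(\Gamma)$ consists of the modules with finite-dimensional total cohomology. Paths are composed like maps. A superscript $\Z$ refers to Adams-graded modules, with Adams shift $(1)$, as in \cite{FW}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Twisted potentials}
Let $Q$ be a quiver with vertex set $I$ and finitely many arrows at each vertex. Put $F=\bigoplus_{i,j}e_jFe_i$, where $e_jFe_i$ is the space of possibly infinite linear combinations of paths from $i$ to $j$. Let $\fm^N$ be the part of $F$ supported on paths of length at least $N$. For a graded quiver, we complete in each degree separately. If $I$ is infinite, an identity involving a sum over all arrows is read in each component $e_j(-)e_i$.

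\begin{Def}\label{Def:twisted}
A \emph{twisted potential} $(\sigma,f)$ on $Q$ consists of a continuous automorphism $\sigma$ of $F$ which permutes the vertices, $\sigma(e_i)=e_{\sigma i}$, and of elements $f_\alpha\in e_i\fm^2e_{\sigma j}$, one for each arrow $\alpha\colon i\to j$, such that
\begin{equation}\label{eq:twisted}
\sum_\alpha\alpha f_\alpha=\sum_\alpha f_\alpha\,\sigma(\alpha).
\end{equation}
Add to $Q$ an arrow $r_\alpha\colon\sigma j\to i$ of degree $-1$ for each $\alpha\colon i\to j$, and an arrow $t_i\colon\sigma i\to i$ of degree $-2$ for each vertex $i$. Put $t=\sum_it_i$. The \emph{Ginzburg dg algebra} $\Gamma(Q,\sigma,f)$ is the completed path algebra of this graded quiver, with the continuous differential
\begin{equation}\label{eq:diff}
d\alpha=0,\qquad dr_\alpha=f_\alpha,\qquad dt=\sum_\alpha\bigl(\alpha r_\alpha-r_\alpha\,\sigma(\alpha)\bigr).
\end{equation}
\end{Def}

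Equation \eqref{eq:twisted} says that $d^2t=0$. For a potential $W$ without terms of length less than three, the choice $\sigma=\mathrm{id}$, $f_\alpha=\partial_\alpha W$ gives the usual complete Ginzburg dg algebra $\Gamma(Q,W)$. Here $\partial_\alpha w=\sum_{w=u\alpha v}vu$ for a cycle $w$.

\subsection{Minimal models}
Let $\Gamma$ be a non-positive dg category with object set $I$, such that $H^m(P_i)$ is finite-dimensional for all $m$ and $i$. Assume that the objects are pairwise non-isomorphic in $A=H^0(\Gamma)$ and have local endomorphism rings with residue field $k$. Let $S_i$ be the simple top of $H^0(P_i)$.

The following is a standard form of Koszul duality; compare \cite[Theorem~4.4]{Fushimi} and the appendix to \cite{KYang}. We recall the argument because $I$ may be infinite.

\begin{Lem}\label{Lem:minimal}
Suppose that $\bigoplus_j\Ext^*(S_i,S_j)$ and $\bigoplus_j\Ext^*(S_j,S_i)$ are finite-dimensional for every $i$. Then $\Gamma$ is quasi-equivalent, by the identity on $I$, to the completed path algebra of a graded quiver with a continuous differential $d$. For $p\geq1$, the arrows $j\to i$ of degree $1-p$ form a basis of $D\Ext^p(S_i,S_j)$. The differential has no constant or linear part, and its quadratic part is dual, up to signs, to the Yoneda product.
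\end{Lem}

\begin{proof}
Let $E$ be the dg category formed by cofibrant resolutions of the $S_i$, and let $S$ be the corresponding bimodule. Then $H^{<0}(E)=0$ and $H^0(E)=\bigoplus_Ik$. Hence $E$ has an augmented minimal $A_\infty$-model whose augmentation ideal $\overline E$ lies in degrees $\geq1$ \cite{LH}.

Consider the contravariant functors $K=\RHom_\Gamma(-,S)$ and $K'=\RHom_{E^{\mathrm{op}}}(-,S)$. The unit $M\to K'KM$ is invertible for $M=S_i$, and hence on $\pvd(\Gamma)$. Since $\Gamma$ is non-positive, $K$ takes modules with cohomology in degrees $\leq-n$ to modules with cohomology in degrees $\geq n$. Since $\overline E[1]$ lies in degrees $\geq0$, the bar resolution shows that $K'$ takes the latter back to degrees $\leq-n$. As $\tau_{>-n}P_i\in\pvd(\Gamma)$ for all $n$, the unit is invertible on $P_i$.

Thus $K$ is fully faithful on the $P_i$. The modules $KP_i$ are the simple $E^{\mathrm{op}}$-modules. Their derived endomorphism category is computed by the dual of the bar construction of the minimal model, which has the stated form.
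\end{proof}

\section{Cluster-tilting subcategories and twisted potentials}\label{sec:twisted}

Throughout this section, Assumption~\ref{Ass} holds. We use that $\Hom(\ct,\ct[1])=0$, that $\cc=\ct*\ct[1]$, and that $\bS_2\ct=\ct$; see \cite{IYo}. Define a permutation $\sigma$ of $I$ by $T_{\sigma i}\cong\bS_2T_i$.

\subsection{The connective cover}
Let $\Gamma$ be the dg category with object set $I$ and
\[\Gamma(i,j)=\tau_{\leq0}\,\cdg(T_i,T_j).\]
Put $A=H^0(\Gamma)$. For $X\in\cc$, consider the dg $\Gamma$-modules
\[LX=\bigoplus_i\cdg(T_i,X),\qquad GX=\tau_{\leq0}LX.\]
Thus $GT_i=P_i$. Since $X[m]\in\ct*\ct[1]$, the module $H^m(LX)$ is a quotient of $H^0(LT')$ for some $T'\in\ct$, and so it is finite-dimensional. The dg functor $\Gamma\to\cdg$ induces a triangle functor $\Phi\colon\per(\Gamma)\to\cc$ with $\Phi P_i=T_i$ and
\begin{equation}\label{eq:adj}
\RHom_\Gamma(P,LX)\simeq\cdg(\Phi P,X)\qquad(P\in\per(\Gamma),\ X\in\cc).
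\end{equation}
The next lemma follows the approach of \cite{KY3,KL}.

\begin{Lem}\label{Lem:cover}
\begin{enumerate}
\item We have $\pvd(\Gamma)\subseteq\per(\Gamma)$, and $\Phi$ vanishes on $\pvd(\Gamma)$.
\item For a finite-dimensional $A$-module $M$, the complex $\RHom_\Gamma(M,P_j)$ has cohomology only in degree $3$, and
\[\Ext^3_\Gamma(M,P_j)\cong\Hom_A\bigl(M,H^2(LT_j)\bigr),\]
naturally in $M$ and $T_j$.
\item $\Phi$ induces an equivalence $\per(\Gamma)/\pvd(\Gamma)\xrightarrow{\sim}\cc$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Let $X\to Y\to Z\to X[1]$ be a triangle of $\cc$, lifted to $\cdg$, and let $N$ be the cokernel of $H^0(LY)\to H^0(LZ)$. The long exact cohomology sequence gives a triangle
\begin{equation}\label{eq:trunc}
GX\longrightarrow\fib(GY\to GZ)\longrightarrow N[-1]\longrightarrow GX[1].
\end{equation}
For any $X$, choose a triangle $B_2\to B_1\to X\to B_2[1]$ with $B_1,B_2\in\ct$. For this triangle $N=0$, since $\Hom(\ct,B_2[1])=0$. Hence $GX$ is the cone of $GB_2\to GB_1$. In particular, $GX$ is perfect, and the morphism $\Phi GX\to X$ given by \eqref{eq:adj} is invertible.

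By local boundedness, there is a morphism $B_0\to T_i$ in $\ct$ such that $H^0(LB_0)\to H^0(LT_i)$ has cokernel $S_i$. Let $X$ be its cocone, and choose $B_1,B_2$ for $X$ as above. Then \eqref{eq:trunc} shows that $\Phi S_i=0$ and that
\begin{equation}\label{eq:res}
S_i\in P_i*GB_0[1]*GB_1[2]*GB_2[3].
\end{equation}
The $S_i$ generate $\pvd(\Gamma)$, so (1) follows.

(2) By \eqref{eq:res} and induction on the length of $M$, the cohomology of $\RHom(M,P_j)$ lies in degrees $\leq3$. By (1) and \eqref{eq:adj}, we have $\RHom(M,LT_j)=0$. Since $H^1(LT_j)=0$, it follows that
\[\RHom(M,P_j)\simeq\RHom(M,\tau_{\geq2}LT_j)[-1].\]
The right-hand side has cohomology in degrees $\geq3$, and its third cohomology is the stated Hom space.

(3) The modules $\tau_{\leq-n}P_i$ are perfect by (1), and $\Phi$ sends them to $T_i$. If $Y\to P_i$ has its cone in $\pvd(\Gamma)$, then $\tau_{\leq-n}P_i\to P_i$ factors through $Y$ for $n\gg0$. Hence the space of morphisms from $P_i$ to $P_j[m]$ in the quotient is
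\[\varinjlim_n\Hom(\tau_{\leq-n}P_i,P_j[m]).\]
By \eqref{eq:adj}, the cone of $\RHom(\tau_{\leq-n}P_i,P_j)\to\cdg(T_i,T_j)$ is $\RHom(\tau_{\leq-n}P_i,\tau_{\geq2}LT_j)$. Its cohomology lies in degrees $\geq n+2$, so the colimit is $\Hom_\cc(T_i,T_j[m])$. Thus the induced functor is fully faithful. It is dense because $\Phi GX\cong X$.
\end{proof}

\begin{Lem}\label{Lem:Frob}
We have $\Ext^p(S_i,S_j)=0$ for $p>3$. The space $\Ext^3(S_i,S_j)$ is one-dimensional if $j=\sigma i$, and zero otherwise. The Yoneda pairings
\[\Ext^{3-p}(S_j,S_{\sigma i})\times\Ext^p(S_i,S_j)\longrightarrow\Ext^3(S_i,S_{\sigma i})\]
are perfect.
\end{Lem}

\begin{proof}
Since $T_{\sigma l}[2]\cong\bS T_l$, the $A$-module $H^2(LT_{\sigma l})$ is the injective module $D(Ae_l)$. By Lemma~\ref{Lem:cover}(2), the left $\Gamma$-module $\RHom(S_i,\Gamma)$ has one-dimensional cohomology, in degree $3$ and at the vertex $\sigma i$. As $\Gamma$ is non-positive, this module is isomorphic to $(DS_{\sigma i})[-3]$. Since $S_i$ is perfect, we obtain
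\[D\RHom(S_i,N)\simeq D\bigl(N\lten_\Gamma(DS_{\sigma i})[-3]\bigr)\simeq\RHom(N,S_{\sigma i}[3]),\]
naturally in $N\in\pvd(\Gamma)$. All assertions follow from this and the Yoneda lemma.
\end{proof}

\subsection{A normal form}
Lemma~\ref{Lem:Frob} concerns only the binary product on the Ext algebra. We now show that this is enough to put the whole differential of the generators of degree $-2$ into the form \eqref{eq:diff}. The argument involves no division by integers.

\begin{Thm}\label{Thm:twisted}
The dg category $\Gamma$ is quasi-equivalent to $\Gamma(Q,\sigma,f)$ for a twisted potential $(\sigma,f)$ whose action on the vertices is the permutation $\sigma$ defined above. Consequently,
\[\cc\simeq\per(\Gamma(Q,\sigma,f))/\pvd(\Gamma(Q,\sigma,f)).\]
\end{Thm}

\begin{proof}
The $S_i$ are perfect, so $\bigoplus_j\Ext^*(S_i,S_j)$ is finite-dimensional. By Lemma~\ref{Lem:Frob}, so is $\bigoplus_j\Ext^*(S_j,S_i)$. We may therefore replace $\Gamma$ by the model of Lemma~\ref{Lem:minimal}. Its generators have degrees $0$, $-1$ and $-2$. Those of degree $0$ form a quiver $Q$, and we keep the notation $F$ and $\fm$. There is exactly one generator $t_i\colon\sigma i\to i$ of degree $-2$ for each $i$. For degree reasons, each path in $dt_i$ contains exactly one arrow of degree $-1$.

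\emph{Step 1: the quadratic part.}
The quadratic part of $dt$ has two components, according to the position of the arrow of degree $-1$. They are dual to the pairings of Lemma~\ref{Lem:Frob} with $p=1$ and $p=2$. The first pairing provides a basis $(r_\alpha)$ of the arrows of degree $-1$, with $r_\alpha\colon\sigma j\to i$ for $\alpha\colon i\to j$, in which the first component is $\sum\alpha r_\alpha$. The second component is then $-\sum r_\alpha s_\alpha$, where $s_\alpha$ is a linear combination of arrows $\sigma i\to\sigma j$. Since the second pairing is perfect, the $s_\alpha$ form a basis of the arrow space of $Q$. Thus
\begin{equation}\label{eq:error}
dt=\sum_\alpha(\alpha r_\alpha-r_\alpha s_\alpha)+\varepsilon,
\end{equation}
where all paths in $\varepsilon$ have length at least $3$.

\emph{Step 2: moving the error term.}
Suppose that \eqref{eq:error} holds, where the $r_\alpha$ and $s_\alpha$ have the same linear parts as in Step~1. In particular, the $r_\alpha$ are free topological generators in degree $-1$. Expand $\varepsilon$ in the monomials $p\,r_\beta\,q$, with $p$ and $q$ paths in $Q$. We say that $\varepsilon$ has \emph{type} $(N,h)$ if all its monomials have length at least $N$, and $p$ has length at most $h$ in those of length exactly $N$. An error term of length at least $N$ always has type $(N,N-1)$.

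Let $\varepsilon$ have type $(N,h)$ with $N\geq3$. Separating the monomials with $p$ non-trivial from those with $p$ trivial, we write
\[\varepsilon=\sum_\alpha\alpha u_\alpha-\sum_\alpha r_\alpha v_\alpha,\qquad v_\alpha\in F.\]
Here $u_\alpha$ is parallel to $r_\alpha$, the element $v_\alpha$ is parallel to $s_\alpha$, and both have length at least $N-1\geq2$. Put $r'_\alpha=r_\alpha+u_\alpha$ and $s'_\alpha=s_\alpha+v_\alpha$. Then
\[dt=\sum_\alpha(\alpha r'_\alpha-r'_\alpha s'_\alpha)+\varepsilon',\qquad\varepsilon'=\sum_\alpha u_\alpha s'_\alpha.\]
In $u_\alpha$, the first arrow of $p$ has been removed. Rewriting $\varepsilon'$ in the generators $r'_\beta$ does not affect its terms of length $N$. Hence $\varepsilon'$ has type $(N,h-1)$ if $h>0$, and length at least $N+1$ if $h=0$.

\emph{Step 3: passing to the limit.}
Applying Step~2 $N$ times raises the length of the error from $N$ to $N+1$, and changes $r_\alpha$ and $s_\alpha$ only by terms of length at least $N-1$. Hence the process converges, and in the limit \eqref{eq:error} holds with $\varepsilon=0$. Define a continuous endomorphism of $F$ by $\sigma(e_i)=e_{\sigma i}$ and $\sigma(\alpha)=s_\alpha$. Its linear part is invertible, so it is an automorphism. Put $f_\alpha=dr_\alpha$. These elements lie in $\fm^2$ because the model is minimal, and $d^2t=0$ gives \eqref{eq:twisted}.

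The last assertion follows from Lemma~\ref{Lem:cover}(3). Since $\Phi$ comes from a dg functor, the equivalence lifts to a quasi-equivalence between the dg quotient and $\cdg$.
\end{proof}

\subsection{The Calabi--Yau case}
In the next proposition, $2$-Calabi--Yau means only that there is a bifunctorial isomorphism $D\Hom(X,Y)\cong\Hom(Y,X[2])$ in $\cc$. Let $J\subseteq F$ be the closed ideal generated by the $f_\alpha$, so that $A=F/J$.

\begin{Prop}\label{Prop:CY}
Suppose that $I$ is finite and that $\cc$ is $2$-Calabi--Yau. Then the twisted potential in Theorem~\ref{Thm:twisted} can be chosen so that $\sigma$ fixes the vertices and $\sigma(\alpha)-\alpha\in J$ for every arrow $\alpha$. In particular, $\sum_\alpha[\alpha,f_\alpha]\in J^2$.
\end{Prop}

\begin{proof}
The vertices are fixed because $\bS_2T_i\cong T_i$. Put $l=\prod_Ike_i$, and let $M,N$ be finite-dimensional $A$-modules. We compute $D\Ext^3_\Gamma(M,N)$ in two ways.

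The Calabi--Yau property identifies the $A$-bimodule $\bigoplus_jH^2(LT_j)$ with $DA$. By Lemma~\ref{Lem:cover}(2), we get $\Ext^3(M,\Gamma)\cong DM$, and hence $\Ext^3(M,N)\cong N\otimes_ADM$. Therefore $D\Ext^3(M,N)\cong\Hom_A(N,M)$.

On the other hand, let $V$ be the span of the generators $\alpha,r_\alpha,t_i$. The standard exact sequence
\[0\longrightarrow M\otimes_lV\otimes_l\Gamma\longrightarrow M\otimes_l\Gamma\longrightarrow M\longrightarrow0\]
gives a cofibrant resolution of $M$. By \eqref{eq:diff}, it identifies $\Ext^3(M,N)$ with the quotient of $\Hom_l(M,N)$ by the maps
\[m\longmapsto\varphi(m\alpha)-\varphi(me_j)\,\sigma(\alpha),\qquad \alpha\colon i\to j,\quad\varphi\in\Hom_k(Me_i,Ne_j),\]
where $\varphi$ is extended by zero to $M$ and the two terms are read in the components of $t_j$ and $t_i$, respectively. Explicitly, such a map sends $m\in Me_j$ to $\varphi(m\alpha)$ and $m\in Me_i$ to $-\varphi(m)\sigma(\alpha)$; these two contributions are added if $i=j$. Dualizing by the trace pairing, we obtain an isomorphism, natural in $M$ and $N$,
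\[\Hom_A(N,M)\cong\{\psi\in\Hom_l(N,M)\mid\psi(n\,\sigma(\alpha))=\psi(n)\alpha\text{ for all }n,\alpha\}.\]

Let $\psi_M$ correspond to $\mathrm{id}_M$. By naturality, the $\psi_M$ commute with all $A$-linear maps. In particular, $\psi_A$ commutes with left multiplications, so it is right multiplication by an element $u\in\bigoplus_ie_iAe_i$. We have $\sigma(\alpha)u=u\alpha$ in $A$. Since $\psi_{S_i}\neq0$, naturality for $A\to S_i$ shows that $u$ is invertible.

Lift $u$ to a unit $\tilde u\in\bigoplus_ie_iFe_i$, and replace $t$ and $r_\alpha$ by $t\tilde u$ and $r_\alpha\tilde u$. Then \eqref{eq:diff} holds with $f_\alpha\tilde u$ in place of $f_\alpha$ and $\tilde u^{-1}\sigma(\alpha)\tilde u$ in place of $\sigma(\alpha)$. The ideal $J$ is unchanged, and the new automorphism is the identity modulo $J$. Finally, \eqref{eq:twisted} gives $\sum[\alpha,f_\alpha]=\sum f_\alpha(\sigma(\alpha)-\alpha)$.
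\end{proof}

\begin{Ex}
Suppose in addition that $Q$ is acyclic. Then there is no path opposite to an arrow, so $f=0$ and $J=0$. Hence $\sigma=\mathrm{id}$ and $\Gamma\simeq\Gamma(Q,0)$. This recovers the theorem of Keller--Reiten \cite{KR}, at the level of dg enhancements.
\end{Ex}

\section{Recognition of graded cluster categories}\label{sec:graded}

Let $\overline Q$ be a finite quiver with an Adams grading, and let $W$ be a possibly infinite potential of Adams degree $-1$. The \emph{graded Ginzburg dg algebra} $\Gamma(\overline Q,W)$ is defined as in Section~\ref{sec:prelim}, with $\deg r_\alpha=-1-\deg\alpha$ and $\deg t_i=-1$, and is completed in each bidegree. In the conventions of \cite{FW}, its Gorenstein parameter is $1$. Unlike \cite{FW}, we allow arrows of positive Adams degree.

\begin{Thm}\label{Thm:graded}
Under Assumption~\ref{Ass}, suppose that $\Z$ acts freely on $I$ through $\bS_2$, with finitely many orbits. Then there is a graded Ginzburg dg algebra $B=\Gamma(\overline Q,W)$, with $H^0(B)$ finite-dimensional, and a triangle equivalence
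\[\per^{\Z}(B)/\pvd^{\Z}(B)\xrightarrow{\ \sim\ }\cc\]
taking $\add\{B(p)\mid p\in\Z\}$ to $\ct$.
\end{Thm}

\begin{proof}
Let $\Gamma=\Gamma(Q,\sigma,f)$ be given by Theorem~\ref{Thm:twisted}.

\emph{Step 1: we may assume that $\sigma$ permutes the arrows.}
The group $\Z$ acts freely on $I\times I$. Choose one pair $(i,j)$ in each orbit, and consider the elements $\sigma^m(\alpha)$, where $m\in\Z$ and $\alpha\colon i\to j$ is an arrow for one of the chosen pairs. Their classes form a basis of $\fm/\fm^2$. So they are a new system of arrows $\beta$ for $F$, and $\sigma$ permutes them.

We check that $dt$ keeps the form \eqref{eq:diff}, with the same $\sigma$. Let $p=\beta_1\cdots\beta_m$ be a path in the new arrows which is parallel to an old arrow $\alpha$. There is a telescoping identity
\[p\,r_\alpha-r_\alpha\,\sigma(p)=\sum_{c=1}^m\bigl(\beta_cw_c-w_c\,\sigma(\beta_c)\bigr),\qquad w_c=\beta_{c+1}\cdots\beta_m\,r_\alpha\,\sigma(\beta_1\cdots\beta_{c-1}).\]
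Expand each old arrow in the new ones and apply this identity to every term. We obtain
\[dt=\sum_\beta\bigl(\beta r'_\beta-r'_\beta\,\sigma(\beta)\bigr).\]
The sum defining $r'_\beta$ converges, since only finitely many paths of a given length pass through $\beta$. The linear parts of the $r'_\beta$ arise from the $r_\alpha$ by the transpose of the invertible matrix expressing the old arrows in the new ones modulo $\fm^2$. Hence the $r'_\beta$ are again free topological generators. We now rename the new generators $\alpha$ and $r_\alpha$, and put $f_\alpha=dr_\alpha$.

\emph{Step 2: $\sigma$ extends to $\Gamma$.}
Let $\Omega_\ell$ be the set of paths of length $\ell$ from $\sigma j$ to $j$, for varying $j$. The twisted rotation
\[\rho(\alpha p)=p\,\sigma(\alpha)\]
is a permutation of $\Omega_\ell$ with $\rho^\ell=\sigma$. The formal sum $\omega=\sum\alpha f_\alpha$ is supported on $\bigcup_{\ell\geq3}\Omega_\ell$, and \eqref{eq:twisted} says that $\rho(\omega)=\omega$. Applying this in each length, we get $\sigma(\omega)=\omega$, and therefore $f_{\sigma\alpha}=\sigma(f_\alpha)$. Thus $r_\alpha\mapsto r_{\sigma\alpha}$ and $t_i\mapsto t_{\sigma i}$ extend $\sigma$ to a dg automorphism of $\Gamma$.

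\emph{Step 3: the potential.}
Put $\overline Q=Q/\sigma$, which is a finite quiver. Identify $I$ with $\overline Q_0\times\Z$ so that $\sigma(i,p)=(i,p+1)$. Give the orbit of an arrow $(i,p)\to(j,q)$ the Adams degree $q-p$. Then $\Omega_\ell/\sigma$ is the set of closed paths in $\overline Q$ of length $\ell$ and Adams degree $-1$, and $\rho$ induces the ordinary rotation on it. Hence $\omega$ descends to a rotation-invariant sum $\overline\omega$ of such paths.

A closed path of Adams degree $-1$ is not a proper power. So $\Z/\ell$ acts freely on $\Omega_\ell/\sigma$. Let $W$ be the sum of one term of $\overline\omega$ from each rotation orbit. By freeness,
\[\sum_\alpha\alpha\,\partial_\alpha W=\overline\omega\]
in any characteristic. Therefore $\partial_\alpha W$ is the image of $f_\alpha$.

It follows that $\Gamma$ is the $\Z$-covering of $B=\Gamma(\overline Q,W)$, that is,
\[\Gamma\bigl((i,p),(j,q)\bigr)=e_jB_{q-p}e_i,\]
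compatibly with composition and differentials. Hence dg $\Gamma$-modules are the same as Adams-graded dg $B$-modules, and the representable ones are the Adams shifts of the $e_iB$. The algebra $H^0(B)$ is finite-dimensional because $\ct$ is locally bounded and $\overline Q_0$ is finite. Theorem~\ref{Thm:twisted} now gives the equivalence.
\end{proof}

\begin{Ex}
Let $k$ be algebraically closed, of any characteristic. Let $R$ be a connected graded Gorenstein isolated singularity of dimension three, with $\omega_R\cong R(a)$ and $a\neq0$. On $\underline{\mathrm{CM}}^{\Z}(R)$, graded Auslander--Reiten duality gives $\bS_2=(a)$, and this functor acts freely on indecomposables. The ungraded stable Hom spaces are finite-dimensional. Hence, if $\add\{M(p)\mid p\in\Z\}$ is $2$-cluster-tilting for some $M$, then $\underline{\mathrm{CM}}^{\Z}(R)$ is the graded cluster category of a Jacobi-finite quiver with potential. No positivity of the grading on $\End_R(M)$ is needed.
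\end{Ex}

\section{Unreachable objects}\label{sec:reach}

\subsection{Higher cluster categories}
Let $T$ be a basic $n$-cluster-tilting object in a Hom-finite Krull--Schmidt $n$-Calabi--Yau category. Its \emph{left mutation} at an indecomposable summand $T_i$ replaces $T_i$ by the cone of a minimal left $\add(T/T_i)$-approximation. The result is again $n$-cluster-tilting, and right mutation is the inverse operation \cite{IYo}. These mutations are the edges of the \emph{mutation graph}.

\begin{Lem}\label{Lem:fixed}
Suppose that a triangle autoequivalence $\iota$ fixes each indecomposable summand of $T$ up to isomorphism. Then the same holds for every object in the component of $T$.
\end{Lem}

\begin{proof}
The functor $\iota$ takes a minimal $\add(T/T_i)$-approximation of $T_i$ to another one. Such approximations, and their cones, are unique up to isomorphism.
\end{proof}

Let $\Lambda$ be the algebra \eqref{eq:Lambda}. We regard its modules as representations of the displayed quiver, with indecomposable projectives $P_i$ and injectives $I_i$. Let $\iota$ be the automorphism exchanging $x$ and $y$. It fixes each $P_i$. Consider the representations
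\[E=\bigl(k\xrightarrow{x}k\xrightarrow{y}k\xrightarrow{x}k\bigr),\qquad E'=\iota E=\bigl(k\xrightarrow{y}k\xrightarrow{x}k\xrightarrow{y}k\bigr),\]
where the displayed arrows act by the identity and the others by zero. The following calculation is the one underlying \cite{Dugas}.

\begin{Lem}\label{Lem:E}
The objects $E$ and $E'$ are $3$-spherical in $\cd^b(\Lambda)$, and
\[\RHom(E,E')=0=\RHom(E',E).\]
\end{Lem}

\begin{proof}
There are exact sequences
\[0\to P_4\to P_3\to P_2\to P_1\to E\to0,\qquad0\to E\to I_4\to I_3\to I_2\to I_1\to0,\]
in which the maps between projectives, and between injectives, are induced by the arrows $y$. The Nakayama functor takes the projective resolution to the injective one, so $\bS E\cong E[3]$. For a representation $M$, the complex $\RHom(E,M)$ is
\[M_1\xrightarrow{y}M_2\xrightarrow{y}M_3\xrightarrow{y}M_4.\]
For $M=E$, its cohomology is $k$ in degrees $0$ and $3$, and zero otherwise. For $M=E'$, it is acyclic. Applying $\iota$ gives the remaining assertions.
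\end{proof}

Let $\psi$ and $\psi'=\iota\psi\iota$ be the spherical twists \cite{ST} along $E$ and $E'$. By Lemma~\ref{Lem:E},
\begin{equation}\label{eq:twists}
\psi E\cong E[-2],\qquad\psi E'\cong E',\qquad\psi'E\cong E,\qquad\psi'E'\cong E'[-2].
\end{equation}

Fix $n\geq4$ and put $\bS_n=\bS[-n]$. The algebra $\Lambda$ has global dimension $3$. Hence $\bS_n^{-1}$ maps $\cd^{\leq0}$ to $\cd^{\leq3-n}$, and $\bS_n$ maps $\cd^{\geq0}$ to $\cd^{\geq n-3}$. In particular,
\begin{equation}\label{eq:vanish}
\Hom(\Lambda,\bS_n^j\Lambda)=0\qquad(j\neq0).
\end{equation}
Let $\Pi_{n+1}(\Lambda)$ be the Calabi--Yau completion \cite{KellerCY}, and put
\[\cc_n(\Lambda)=\per(\Pi_{n+1}(\Lambda))/\pvd(\Pi_{n+1}(\Lambda)).\]
By \cite{Guo}, this category is Hom-finite and $n$-Calabi--Yau, and it is the triangulated hull of $\cd^b(\Lambda)/\bS_n$. The canonical functor $\pi\colon\cd^b(\Lambda)\to\cc_n(\Lambda)$ satisfies
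\begin{equation}\label{eq:orbit}
\Hom(\pi X,\pi Y)=\bigoplus_{j\in\Z}\Hom(X,\bS_n^jY),
\end{equation}
and $\pi\Lambda$ is $n$-cluster-tilting. In the language of \cite{FW}, the categories $\cc_n(\Lambda)$ arise by weighted totalization from the single graded cluster category $\cd^b(\Lambda)$.

The functors $\iota$ and $\psi$ are given by invertible complexes of bimodules. By the Morita invariance of Calabi--Yau completions \cite{KellerCY}, they induce autoequivalences of $\cc_n(\Lambda)$ which commute with $\pi$.

\begin{Thm}\label{Thm:reach}
For $m\in\Z$, the object $T^{(m)}=\pi(\psi^m\Lambda)$ is $n$-cluster-tilting and is joined to $T^{(m)}[1]$ by four left mutations. These objects lie in pairwise different components of the mutation graph of $\cc_n(\Lambda)$.
\end{Thm}

\begin{proof}
Put $T=T^{(0)}$ and $T_i=\pi P_i$. By \eqref{eq:vanish} and \eqref{eq:orbit}, we have $\Hom(T_i,T_j)=\Hom(P_i,P_j)=0$ for $i<j$. Also $\Hom(T_i,T_j[1])=0$ for all $j$. Hence $T_i$ has no non-zero morphism to
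\[T_1[1]\oplus\cdots\oplus T_{i-1}[1]\oplus T_{i+1}\oplus\cdots\oplus T_4.\]
So left mutation at $1,2,3,4$, in this order, shifts one summand at a time and leads from $T$ to $T[1]$. Applying $\psi^m$ proves the first assertion.

For the second, it suffices to show that $m=0$ whenever $T^{(m)}$ lies in the component of $T$. In that case, Lemma~\ref{Lem:fixed} gives
\[\pi(\psi^mP_1)\cong\pi(\iota\psi^mP_1)\cong\pi(\psi'^mP_1).\]
Both $\psi^mP_1$ and $\psi'^mP_1$ have endomorphism algebra $k$. Decompose two mutually inverse isomorphisms according to \eqref{eq:orbit}. Some pair of components has non-zero, hence invertible, composite. Therefore
\[\psi'^mP_1\cong\bS_n^j\psi^mP_1\qquad\text{in }\cd^b(\Lambda)\]
for some $j\in\Z$. Apply $\RHom(-,E)$ and $\RHom(-,E')$. We have $\RHom(P_1,E)=k=\RHom(P_1,E')$, and $\bS_n^{-1}$ acts on $E$ and $E'$ by $[n-3]$. Using \eqref{eq:twists}, we obtain
\[k\cong k[2m+(n-3)j],\qquad k[2m]\cong k[(n-3)j].\]
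Hence $4m=0$.
\end{proof}

\begin{Rem}\label{Rem:two}
For $n=2$, rigid objects are determined by their indices \cite{DK}. An autoequivalence fixing each summand of one cluster-tilting object therefore fixes all rigid objects. Thus Lemma~\ref{Lem:fixed} gives no obstruction in the setting of the original reachability conjecture.
\end{Rem}

\subsection{Stability conditions in dimension three}
Let $k=\mathbb C$. Let $Q$ be the Markov quiver, with vertex set $\Z/3$ and arrows $x_i,y_i\colon i\to i+1$, and put
\[W=x_3x_2x_1+y_3y_2y_1-y_3x_2y_1x_3y_2x_1.\]
This is the potential of the once-punctured torus. It is non-degenerate \cite{LF} and Jacobi-finite \cite{LadSurf}. Put $\Gamma=\Gamma(Q,W)$ and $\cd=\pvd(\Gamma)$. The category $\cd$ is $3$-Calabi--Yau \cite{KellerCY,KYang}. Its standard heart $\ch$ is the category of finite-dimensional modules over the Jacobian algebra. The pair $(Q,W)$ is isomorphic to its opposite, so we may regard these modules as representations of $Q$.

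Exchanging $x_i$ and $y_i$ for all $i$ preserves $W$ up to rotation. This defines an involution $\iota$ of $\cd$ which preserves $\ch$ and fixes the three simple objects. In particular, $\iota$ acts trivially on $K_0(\cd)$.

Let $M$ be the representation of dimension vector $(1,1,1)$ on which $x_1$ and $y_2$ act by $1$ and the other arrows by $0$. Then $\iota M\not\cong M$.

\begin{Lem}\label{Lem:M}
The object $M$ is $3$-spherical in $\cd$.
\end{Lem}

\begin{proof}
The Jacobian relations identify each of the paths $x_{i+1}x_i$ and $y_{i+1}y_i$ with a path through five distinct arrows. Hence $M$ satisfies them, and clearly $\End(M)=k$. In a first-order deformation of $M$, these paths of length five still act by zero. The relations $x_2x_1=x_1x_3=y_2y_1=y_3y_2=0$ then force $x_2,x_3,y_1,y_3$ to remain zero. The deformations of $x_1$ and $y_2$ are removed by rescaling the bases. Thus $\Ext^1(M,M)=0$, and Calabi--Yau duality gives the remaining Ext groups.
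\end{proof}

Let $\phi$ be the spherical twist along $M$. Let $\Stab^\circ\subseteq\Stab(\cd)$ be the component containing the stability conditions with heart $\ch$.

\begin{Thm}\label{Thm:stab}
The components $\phi^m(\Stab^\circ)$, $m\in\Z$, are pairwise different. No non-zero power of $\phi$ belongs to the group generated by the shift and the spherical twists along the simple objects of $\ch$.
\end{Thm}

\begin{proof}
We first show that the heart $\phi^m\ch$ is not $\iota$-stable for $m\geq2$. Suppose that it is. Its simple objects have distinct classes in $K_0(\cd)$, so $\iota$ fixes each of them. Let $S$ be the simple top of $M$, and put $X=\phi^mS$. Then $\iota X\cong X$.

The cone of the natural morphism $S\to X$ is an iterated extension of shifts of $M$. By Lemma~\ref{Lem:M}, the subcategory $\add M\subseteq\ch$ is closed under kernels, cokernels and extensions. So the cohomology objects of this cone lie in $\add M$, and hence $H^i(X)\in\add M$ for $i\neq-1,0$. These objects are also fixed by $\iota$. Since $\iota M\not\cong M$, they vanish. There are no extensions of degree greater than $3$ between objects of $\ch$, so $\Hom(M,X[p])=0$ for $p\geq4$. On the other hand, $\phi M\cong M[-2]$ gives
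\[\Hom(M,X[2m])\cong\Hom(\phi^mM,\phi^mS)\cong\Hom(M,S)\neq0.\]
This is a contradiction.

The central charge map $\Stab(\cd)\to\Hom(K_0(\cd),\mathbb C)$ is locally injective \cite{Bri}, and it is $\iota$-invariant. Hence the fixed locus of $\iota$ is open. It is also closed, because $\Stab(\cd)$ is Hausdorff. It contains the stability conditions with heart $\ch$, so it contains $\Stab^\circ$. Thus the heart of every point of $\Stab^\circ$ is $\iota$-stable, and $\phi^m(\Stab^\circ)\neq\Stab^\circ$ for $m\geq2$. The integers $m$ with $\phi^m(\Stab^\circ)=\Stab^\circ$ form a subgroup of $\Z$, which must therefore be zero.

Finally, the shift and the twists along the simple objects commute with $\iota$. So every element of the group they generate takes $\ch$ to an $\iota$-stable heart. The second assertion follows in the same way.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Amiot} Claire Amiot, \emph{Cluster categories for algebras of global dimension 2 and quivers with potential}, Ann. Inst. Fourier 59 (2009), 2525--2590.

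\bibitem{AmiotSurvey} Claire Amiot, \emph{On generalized cluster categories}, arXiv:1101.3675.

\bibitem{AO} Claire Amiot and Steffen Oppermann, \emph{Cluster equivalence and graded derived equivalence}, Doc. Math. 19 (2014), 1155--1206.

\bibitem{AS} Michael Artin and William Schelter, \emph{Graded algebras of global dimension 3}, Adv. Math. 66 (1987), 171--216.

\bibitem{BFL} Karin Baur, Changjian Fu and Jian-Rong Li, \emph{A correspondence between additive and monoidal categorifications with application to Grassmannian cluster categories}, preprint.

\bibitem{BSW} Raf Bocklandt, Travis Schedler and Michael Wemyss, \emph{Superpotentials and higher order derivations}, J. Pure Appl. Algebra 214 (2010), 1501--1522.

\bibitem{Bri} Tom Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007), 317--345.

\bibitem{BMRRT} Aslak Bakke Buan, Bethany Marsh, Markus Reineke, Idun Reiten and Gordana Todorov, \emph{Tilting theory and cluster combinatorics}, Adv. Math. 204 (2006), 572--618.

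\bibitem{CHS} Wen Chang, Fabian Haiden and Sibylle Schroll, \emph{Braid group actions on branched coverings and full exceptional sequences}, arXiv:2301.04398.

\bibitem{dense} \emph{Cluster algebras and Jacobian algebras with dense $g$-fans}, arXiv:2612.24232.

\bibitem{DK} Raika Dehy and Bernhard Keller, \emph{On the combinatorics of rigid objects in 2-Calabi--Yau categories}, Int. Math. Res. Not. (2008), rnn029.

\bibitem{Dugas} Alex Dugas, \emph{A family of algebras that are not silting connected}, preprint, 2019.

\bibitem{FW} Li Fan and Yilin Wu, \emph{Graded Higgs categories}, arXiv:2611.41480.

\bibitem{Fushimi} Riku Fushimi, \emph{Contravariant Koszul duality between non-positive and positive dg algebras}, arXiv:2409.08842.

\bibitem{Guo} Lingyan Guo, \emph{Cluster tilting objects in generalized higher cluster categories}, J. Pure Appl. Algebra 215 (2011), 2055--2071.

\bibitem{IYo} Osamu Iyama and Yuji Yoshino, \emph{Mutation in triangulated categories and rigid Cohen--Macaulay modules}, Invent. Math. 172 (2008), 117--168.

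\bibitem{KY3} Martin Kalck and Dong Yang, \emph{Relative singularity categories III: Cluster resolutions}, arXiv:2006.09733.

\bibitem{KellerCY} Bernhard Keller, \emph{Deformed Calabi--Yau completions}, with an appendix by Michel Van den Bergh, J. Reine Angew. Math. 654 (2011), 125--180.

\bibitem{KL} Bernhard Keller and Junyang Liu, \emph{On Amiot's conjecture}, arXiv:2311.06538.

\bibitem{KR} Bernhard Keller and Idun Reiten, \emph{Acyclic Calabi--Yau categories}, Compos. Math. 144 (2008), 1332--1348.

\bibitem{KYang} Bernhard Keller and Dong Yang, \emph{Derived equivalences from mutations of quivers with potential}, Adv. Math. 226 (2011), 2118--2168.

\bibitem{LF} Daniel Labardini-Fragoso, \emph{Quivers with potentials associated to triangulated surfaces}, Proc. Lond. Math. Soc. 98 (2009), 797--839.

\bibitem{LadSurf} Sefi Ladkani, \emph{On Jacobian algebras from closed surfaces}, arXiv:1207.3778.

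\bibitem{LadCY} Sefi Ladkani, \emph{2-CY-tilted algebras that are not Jacobian}, arXiv:1403.6814.

\bibitem{LH} Kenji Lef\`evre-Hasegawa, \emph{Sur les $A_\infty$-cat\'egories}, thesis, Universit\'e Paris 7, 2003.

\bibitem{ST} Paul Seidel and Richard Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001), 37--108.

\bibitem{VdB} Michel Van den Bergh, \emph{Calabi--Yau algebras and superpotentials}, Selecta Math. 21 (2015), 555--603.

\bibitem{ZZ} Yu Zhou and Bin Zhu, \emph{Cluster combinatorics of $d$-cluster categories}, J. Algebra 321 (2009), 2898--2915.

\end{thebibliography}

\end{document}
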